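\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{fullpage, amssymb, mathtools, enumitem, hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\Sg}{\mathbf{S}}
\newcommand{\Lg}{\mathbf{L}}
\newcommand{\Pj}{\mathbf{P}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Stability of Self-Similar Yang-Mills Blowup\\ Beyond the Cauchy Horizon at Critical Regularity}
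\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equivariant Yang-Mills equation in all energy-supercritical dimensions, near its explicit self-similar blowup solution. We prove that this solution is stable in the entire future of the initial surface under perturbations that are small in the scaling critical Sobolev space. The perturbed solution blows up at one point and continues into the future light cone of that point. The continuation is unique among weak solutions that stay close to the profile near the axis, and its deviation from the profile scatters. For smooth localized perturbations the solution is smooth off the future light cone. On the cone it is generically not smooth, and we identify its exact Sobolev regularity in terms of the spectral gap.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper follows solutions of the supercritical equivariant Yang-Mills equation through a stable self-similar singularity and for all later times.

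\subsection{Motivation and related research}
For $\mathfrak{so}(n)$-valued connections on $\RR^{1,n}$ of the form $A_\mu{}^{ij}=-(x^i\delta_\mu^j-x^j\delta_\mu^i)u(t,|x|)$, the Yang-Mills system reduces to the radial wave equation
\begin{equation}\label{YM}
\Box u=\mathcal F(u)\coloneqq-(d-4)\big(|x|^2u^3+3u^2\big),\qquad \Box=\pd_t^2-\Delta_x,
\end{equation}
in $d=n+2$ space dimensions. It is energy-supercritical for $d\geq7$, and the Sobolev exponent left invariant by scaling is
\[
s=\tfrac d2-2 .
\]
Self-similar blowup was constructed by T.~Cazenave, J.~Shatah and A.~S.~Tahvildar-Zadeh \cite{CST}. P.~Bizo\'n \cite{B} for $d=7$, and P.~Biernat and P.~Bizo\'n \cite{BB} for all $d\geq 7$, found the explicit solution
\[
u_T^*(t,x)=u^*(t-T,x),\qquad u^*(t,x)=-\frac{a}{bt^2+|x|^2},
\]
where
\[
a=2\Big(1+\sqrt{\tfrac{d-6}{3(d-4)}}\Big),\qquad b=\tfrac13\Big(2(d-6)+\sqrt{3(d-4)(d-6)}\Big).
\]
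It is smooth except at $(T,0)$. The future light cone $\{t-T=|x|\}$ of this point is its \emph{Cauchy horizon}, beyond which classical Cauchy theory gives no information.

\medskip
Stability of $u_T^*$ in the backward light cone is due to R.~Donninger \cite{D14} and O.~Costin, R.~Donninger, I.~Glogi\'c and M.~Huang \cite{CDGH} for $d=7$, and to I.~Glogi\'c \cite{G1} for odd $d$. The latter paper also settles mode stability in every dimension. Building on the work \cite{BDS} on wave maps, R.~Donninger and M.~Ostermann \cite{DO1} proved stability in the regions $\{0\le t<T+\kappa|x|\}$, $\kappa<1$, for odd $d$ and for smooth perturbations with small support that are small in a high Sobolev norm. This is the theorem that we set out to improve. Afterwards, I.~Glogi\'c \cite{G2} treated the slab $\{0\leq t<T\}$ in all dimensions. The strongest result past the blowup time is \cite{DO2}. It covers the same regions as \cite{DO1} for all $d\geq7$, for perturbations supported in any fixed ball and small in $H^k\times H^{k-1}$ with an integer $k\geq s+\frac32$. The admissible size of the perturbation depends on $\kappa$, so the horizon is not reached, and continuation beyond it is left open in \cite{DO2}.

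\medskip
Several recent works on neighbouring equations address parts of this problem. For wave maps and power nonlinearities, I.~Kadar and L.~Kehrberger \cite{KK} start from characteristic data on the backward cone, with assumed asymptotics that are known in some cases. They reach a portion of the horizon, discuss the regularity there, and extend the solution non-uniquely across it, away from the vertex. Forward stability of self-similar solutions, for data posed \emph{after} the singular time, was proved by A.~Bonk and R.~Donninger \cite{BoD} for wave maps, and by A.~Sanwal, B.~Sch\"orkhuber and D.~Wallauch \cite{SSW} at critical regularity for two equations in effective dimension six. Blowup stability at critical regularity, inside backward cones, is known for certain power nonlinearities and for wave maps in three and four dimensions, see \cite{D17,DW,W} and the references there. To our knowledge, for \eqref{YM} neither critical stability nor stability up to the horizon was known in any dimension.

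\subsection{Statement of the main results}
We write $u[t]=(u(t,\cdot),\pd_tu(t,\cdot))$ and
\[
\HH^\sigma=\dot H^\sigma_{\mathrm{rad}}(\RR^d)\times\dot H^{\sigma-1}_{\mathrm{rad}}(\RR^d).
\]
A \emph{weak solution} on $[0,t_1)$ with data $(u_0,u_1)$ is a radial function $u$ with $|x|^2u\in L^\infty_{\mathrm{loc}}([0,t_1)\times\RR^d)$ whose extension by zero to $t<0$ satisfies $\Box u=\mathcal F(u)+\delta'\otimes u_0+\delta\otimes u_1$ in the sense of distributions on $\{t<t_1\}$.

\begin{theorem}\label{Main1}
Let $d\geq7$ be an integer. There are $\delta_0,\varepsilon_0,M>0$ such that the following holds for every real $\f\in\HH^s$ with $\|\f\|_{\HH^s}\leq\delta_0$.
\begin{enumerate}[itemsep=.5em]
\item There are a time $T$ with $|T-1|\leq M\|\f\|_{\HH^s}$ and a weak solution $u$ of \eqref{YM} on $[0,\infty)$ with data $u_1^*[0]+\f$ such that $v=u-u_T^*$ satisfies $v[\cdot]\in C([0,\infty),\HH^s)$ and
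\[
\sup_{t\geq0}\|v[t]\|_{\HH^s}+\|v\|_{L^2([0,\infty),L^{2d/3}(\RR^d))}+\big\||x|^2v\big\|_{L^\infty([0,\infty)\times\RR^d)}\leq M\|\f\|_{\HH^s}.
\]
The time $T$ and, for each $t$, the pair $v[t]$ depend continuously on $\f$.
\item There is a free wave $v_+$ with $\|v[t]-v_+[t]\|_{\HH^s}\to0$ as $t\to\infty$.
\item Let $\widetilde u$ be a weak solution on $[0,t_1)$, $t_1\leq\infty$, with the same data. If $|x|^2|\widetilde u-u_T^*|\leq\varepsilon_0$ in a neighbourhood of the axis $[0,t_1)\times\{0\}$, then $\widetilde u=u$. In particular, $(T,u)$ is the only pair of a positive time and a global weak solution with these data for which $(u-u_T^*)[\cdot]\in C([0,\infty),\HH^s)$.
\end{enumerate}
\end{theorem}

The second theorem describes this solution for smooth data. Let $\omega_*$ be the \emph{spectral gap} of $u^*$, so that $-\omega_*$ is the largest real part of a stable mode, see \eqref{gap}. We will show that $0<\omega_*<1$ in every dimension. Let $\mathcal D$ be the space of pairs of real radial functions in $C_c^\infty(\RR^d)$.

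\begin{theorem}\label{Main2}
Let $d\geq7$. For $\f\in\mathcal D$ with $\|\f\|_{\HH^s}\leq\delta_0$, the solution from Theorem \ref{Main1} has the following properties.
\begin{enumerate}[itemsep=.5em]
\item It is smooth on the complement of the cone $\{t-T=|x|\}$ in $[0,\infty)\times\RR^d$.
\item For every $0\leq\omega<\omega_*$, the map $t\mapsto(u-u_T^*)[t]$ is bounded and continuous from $[0,\infty)$ to $\HH^{s+\omega}$, and
\[
\frac{|u(t,x)-u_T^*(t,x)|}{|u_T^*(t,x)|}\lesssim_{\f,\omega}\big(|t-T|+|x|\big)^\omega\qquad\text{for all }t\geq0,\ (t,x)\neq(T,0).
\]
\end{enumerate}
The Sobolev exponent in (2) is sharp, in the following sense.
\begin{enumerate}[resume]
\item There is a proper subspace $\mathcal D_0\subset\mathcal D$ such that for every $\f\in\mathcal D\setminus\mathcal D_0$ and all sufficiently small $\varepsilon\neq0$, the solution with data $u_1^*[0]+\varepsilon\f$ is singular along the whole horizon: no point with $t-T=|x|>0$ has a neighbourhood $\mathcal U$ such that $u$ agrees on $\mathcal U\cap\{t-T<|x|\}$ with a function in $L^2(\RR,H^{s+\omega_*}(\RR^d))$.
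\end{enumerate}
\end{theorem}

\begin{remark}
Compared with \cite{DO1,DO2}, the region is the full half-space, smallness is required only in the critical norm, and Theorem \ref{Main1} has no support condition. Since $v[t]$ has a limit in $\HH^s$ as $t\to T$, the perturbation tends to zero locally in similarity variables, from both sides of $T$. Theorem \ref{Main2}(2) extends the pointwise estimate of \cite{DO1} to all of spacetime. We do not reprove the higher order estimates along hyperboloids from those papers.
\end{remark}

\begin{remark}
The exponent $s$ cannot be lowered. Let $\chi$ be a smooth radial cutoff equal to $1$ on the unit ball. The perturbation $\chi(\mu\,\cdot)(u_{1/\mu}^*[0]-u_1^*[0])$ produces blowup by time $1/\mu$, and it tends to zero in $\HH^\sigma$ as $\mu\to\infty$ if $0\leq\sigma<s$.
\end{remark}

\begin{remark}
Some condition is needed for uniqueness, as one expects from \cite{CST}. For $d=7$ we have $u_1^*=-|x|^{-2}$ on the future light cone of $(1,0)$, and $-|x|^{-2}$ solves \eqref{YM}. Since the cone is characteristic, replacing $u_1^*$ by $-|x|^{-2}$ inside it gives a second weak solution with the same data.
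\end{remark}

\begin{remark}
Theorem \ref{Main2}(3) involves only the exterior of the cone. Hence no continuation at all is smooth, although both the data and $u_T^*$ are smooth there. A spectral gap governs the regularity at a Cauchy horizon in a similar way for linear waves on black holes \cite{HV}. We have no closed formula for $\omega_*$. For $d=7$, the numerics in \cite{BC} give $\omega_*\approx0.59$.
\end{remark}

\begin{remark}
All our results concern equivariant solutions. We do not prove stability without symmetry, which for wave maps was recently obtained in backward cones \cite{DM}.
\end{remark}

\subsection{Notation}
Throughout, $d\geq7$ is fixed and
\[
m=\tfrac{d-5}2=s-\tfrac12\geq1 .
\]
Functions are radial unless stated otherwise, and complex-valued in the linear theory. Pairs are written in boldface. The dilations $\D_\mu\f=(\mu^2f_1(\mu\,\cdot),\mu^3f_2(\mu\,\cdot))$ satisfy
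\begin{equation}\label{scal}
\|\D_\mu\f\|_{\HH^\sigma}=\mu^{\sigma-s}\|\f\|_{\HH^\sigma}.
\end{equation}
We denote by $P_k$ the Littlewood-Paley projection to frequencies $|\xi|\simeq2^k$.

Until Section \ref{SecProof} the singularity is placed at the origin and the initial time is $t=-1$. Inserting $u=u^*+v$ in \eqref{YM} gives
\begin{equation}\label{pert}
\Box v=Vv+N(v),\qquad N(v)=-(d-4)\big(3(1+|x|^2u^*)+|x|^2v\big)v^2,
\end{equation}
where
\[
V(t,x)=t^{-2}W\big(|x|/|t|\big),\qquad W(\rho)=3(d-4)a\,\frac{2b-(a-2)\rho^2}{(b+\rho^2)^2}.
\]
The potential $V$ extends smoothly to all $(t,x)\neq0$, is even in $t$, and satisfies $|V|\lesssim(t^2+|x|^2)^{-1}$. We put $\Omega=\{t<|x|\}$. The closed backward cone of any point of $\Omega$ lies in $\Omega$ and so avoids the origin.

\subsection{Strategy of the proof}
We work on the slices $\{t\}\times\RR^d$ and treat $t<0$ and $t>0$ separately.
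\begin{itemize}[itemsep=.5em]
\item\textbf{\emph{Decay off the critical level.}} In similarity variables, free waves decay exponentially in $\HH^{s+\eta}$ as $t\uparrow0$, and in $\HH^{s-\eta}$ as $t\to\infty$. The potential is a compact perturbation, as in \cite{G1,G2}, so only eigenvalues matter. Forward eigenfunctions are supported in the light cone, as was observed in \cite{SSW}. A conformal inversion turns them into unstable backward modes, so none exist.
\item\textbf{\emph{Critical estimates.}} Multiplication by $V$ sends a critical free wave to a source that is square integrable in logarithmic time at \emph{both} levels $s\pm\eta$. Duhamel's formula then converts the exponential decay into Strichartz estimates at level $s$. This resembles the passage from local smoothing to Strichartz estimates in \cite{BPST}. It replaces the resolvent constructions of \cite{D17,DW,W,SSW}, and it allows data at the singular time $t=0$.
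\item\textbf{\emph{The nonlinear problem.}} We use a contraction argument and remove the symmetry mode by adjusting $T$, following \cite{D14,BDS,DO1}. Uniqueness comes from a difference estimate in $\HH^{1/2}$.
\item\textbf{\emph{The horizon.}} Commuting with the scaling field gives smoothness off the cone. A sign argument for a three-term recurrence yields a mode with $-1<\lambda<-\frac12$, and a monodromy argument shows that the leading stable modes are singular at the horizon.
\end{itemize}

\section{The free wave evolution}
Let $q=\frac{2(d-1)}{d-3}$ and $\gamma=\frac{d+1}{2(d-1)}\leq\frac23$.

\begin{definition}
Let $I$ be an interval and $\sigma\in[s,s+1)$. The space $X^\sigma(I)$ consists of all $v$ with $v[\cdot]\in C(I,\HH^\sigma)$ and finite norm
\[
\|v\|_{X^\sigma}^2=\sum_{k\in\ZZ}2^{2k\sigma}\Big(\|P_kv\|_{L^\infty L^2}+2^{-k}\|P_k\pd_tv\|_{L^\infty L^2}+2^{-\gamma k}\|P_kv\|_{L^2L^q}\Big)^2 .
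\]
The space of sources $Y^\sigma(I)$ has the norm $\|F\|_{Y^\sigma}^2=\sum_k2^{2k(\sigma-1)}\|P_kF\|_{L^1L^2}^2$.
\end{definition}

\subsection{Strichartz and smoothing estimates}
The energy inequality and the endpoint Strichartz estimate \cite{KT}, applied to each $P_kv$, give for $t_0\in I$
\begin{equation}\label{Str}
\|v\|_{X^\sigma(I)}\lesssim\|v[t_0]\|_{\HH^\sigma}+\|\Box v\|_{Y^\sigma(I)} .
\end{equation}
By dominated convergence in $k$, if the right-hand side is finite, then $v[t]$ has a limit in $\HH^\sigma$ at a finite endpoint of $I$, and it approaches a free wave at an infinite endpoint. Bernstein's inequality and the Littlewood-Paley theorem give
\begin{equation}\label{emb}
\|v\|_{L^2L^{2d/3}}\lesssim\|v\|_{X^s}.
\end{equation}
We also use the smoothing estimate for $\Box w=F_1+F_2$ on $I=[t_0,t_1]$,
\begin{equation}\label{Kato}
\sup_{t\in I}\|w[t]\|_{\HH^{1/2}}+\big\||x|^{-1}w\big\|_{L^2L^2}\lesssim\|w[t_0]\|_{\HH^{1/2}}+\big\||x|F_1\big\|_{L^2L^2}+\|F_2\|_{L^1\dot H^{-1/2}} .
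\end{equation}
It follows by Plancherel's theorem in $t$ and duality from the uniform bound for $|x|^{-1}(-\Delta-z)^{-1}|x|^{-1}$ on $L^2(\RR^d)$, see \cite{KY,BPST,DA}.

\subsection{Bounds on the potential}
Lemma \ref{mult}(2) and scaling give
\begin{equation}\label{Vbound}
\|tV(t)f\|_{\dot H^{\beta-1}}\lesssim|t|^{\alpha-\beta}\|f\|_{\dot H^\alpha},\qquad\alpha,\beta\in[0,s+1],\quad|\alpha-\beta|\leq1 .
\end{equation}
For functions $\mathbf w$ with values in $\HH^\beta$ we introduce the weighted norm
\[
\|\mathbf w\|_{Z^{\sigma,\beta}(I)}^2=\int_I|t|^{2(\beta-\sigma)}\|\mathbf w(t)\|_{\HH^\beta}^2\,\frac{\mathrm dt}{|t|}.
\]

\begin{lemma}\label{pot}
Let $\sigma\in[s,s+1)$, $0<\eta\leq\min\{\frac12,s+1-\sigma\}$ and $\beta\in\{\sigma-\eta,\sigma+\eta\}$. On any interval,
\[
\|(0,tVv)\|_{Z^{\sigma,\beta}}+\|Vv\|_{Y^\sigma}\lesssim\|v\|_{X^\sigma},\qquad\|Vw\|_{Y^\sigma}\lesssim\|w[\cdot]\|_{Z^{\sigma,\beta}} .
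\]
\end{lemma}

\begin{proof}
Put $\Theta_k(t)=\min\{(2^k|t|)^\eta,(2^k|t|)^{-\eta}\}$. Both $\sum_k\Theta_k(t)$ and $\int\Theta_k(t)\dd t/|t|$ are uniformly bounded. By Schur's test, this kernel maps $\ell^2(\ZZ)$ to $L^2(\mathrm dt/|t|)$ and back. For a function $F$ let
\[
\mathcal M F(t)=\max_{\beta'=\sigma\pm\eta}|t|^{\beta'-\sigma}\|tF(t)\|_{\dot H^{\beta'-1}} .
\]
Then $2^{k(\sigma-1)}\|P_kF(t)\|_{L^2}\lesssim\Theta_k(t)|t|^{-1}\mathcal MF(t)$, so $\|F\|_{Y^\sigma}\lesssim\|\mathcal MF\|_{L^2(\mathrm dt/|t|)}$. Applying \eqref{Vbound} to $P_kv$ with the better of the two choices $\alpha=\sigma\pm\eta$, and to $w$ with $\alpha=\beta$, we get
\[
\mathcal M(Vv)(t)\lesssim\sum_k\Theta_k(t)2^{k\sigma}\|P_kv\|_{L^\infty L^2},\qquad\mathcal M(Vw)(t)\lesssim|t|^{\beta-\sigma}\|w(t)\|_{\dot H^\beta}.
\]
The three estimates follow.
\end{proof}

\subsection{Bounds on the nonlinearity}

\begin{lemma}\label{nonlin}
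The map $N:X^s\to Y^s$ is the sum of a bounded quadratic and a bounded cubic map. If $0\leq\theta\leq\frac14$, $\sigma\geq s$, $\sigma+\theta<s+1$ and $\|v\|_{X^s}\leq1$, then
\[
\|N(v)\|_{Y^{\sigma+\theta}}\lesssim\|v\|_{X^\sigma}\|v\|_{X^{s+\theta}} .
\]
\end{lemma}

\begin{proof}
Let $c_k$ and $c_l'$ be the terms of the $\ell^2$-sums that define $\|v\|_{X^\sigma}$ and $\|w\|_{X^{s+\theta}}$. Bernstein's inequality gives $\|P_lw\|_{L^2L^{d-1}}\lesssim2^{l(1-\gamma-\theta)}c_l'$. Since $\frac1q+\frac1{d-1}=\frac12$,
\[
2^{k(\sigma+\theta-1)}\|P_kv\,P_lw\|_{L^1L^2}\lesssim2^{-(k-l)(1-\gamma-\theta)}c_kc_l' .
\]
For $l\leq k$ the product has frequency $\lesssim2^k$. As $1-\gamma-\theta>0$ and $\sigma+\theta-1>0$, we can sum over $l\leq k$ and over the output frequency. Exchanging the roles of $v$ and $w$ for $l>k$, we obtain
\[
\|vw\|_{Y^{\sigma+\theta}}\lesssim\|v\|_{X^\sigma}\|w\|_{X^{s+\theta}}+\|w\|_{X^\sigma}\|v\|_{X^{s+\theta}} .
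\]
Now let $\zeta$ be $1+|x|^2u^*$, or $|x|^2v$ with $\|v\|_{X^s}\leq1$. By Lemma \ref{mult}, multiplication by $\zeta(t)$ is bounded on $L^2_{\mathrm{rad}}$ and on $\dot H^s_{\mathrm{rad}}$, uniformly in $t$. Hence
\[
\|P_k(\zeta P_lF)\|_{L^1L^2}\lesssim\min\{1,2^{(l-k)s}\}\|P_lF\|_{L^1L^2}.
\]
Because $0<\sigma+\theta-1<s$, multiplication by $\zeta$ is bounded on $Y^{\sigma+\theta}$. Both claims now follow from \eqref{pert}.
\end{proof}

\section{Analysis of the mode equation}
A function $|t|^{-2-\lambda}g(|x|/|t|)$ solves $\Box v=Vv$, for $t<0$ or for $t>0$, if and only if
\begin{equation}\label{mode}
(1-\rho^2)g''+\Big(\frac{d-1}\rho-2(\lambda+3)\rho\Big)g'-(\lambda+2)(\lambda+3)g+Wg=0 .
\end{equation}
The Frobenius indices are $\{0,2-d\}$ at $\rho=0$ and $\{0,m-\lambda\}$ at $\rho=1$. Let $g_\lambda$ be the solution that is regular at $\rho=0$, normalized by $g_\lambda(0)=b^{-2}$, and put
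\[
\Sigma=\{\lambda\in\CC\mid g_\lambda\in C^\infty([0,1])\}.
\]
The function $g_1=(b+\rho^2)^{-2}$ corresponds to the solution $\pd_tu^*$, so $1\in\Sigma$. We rely on the following mode stability theorem.

\begin{theorem}[{Glogi\'c \cite[Section 3]{G1}; \cite{CDGH} for $d=7$}]\label{ms}
For every integer $d\geq7$ we have $\Sigma\cap\{\Re\lambda\geq0\}=\{1\}$.
\end{theorem}

We record three elementary facts. First, $\rho=1$ is a regular singular point. So a solution that is smooth up to $\rho=1$ is analytic there, and the same holds if \eqref{mode} has an analytic right-hand side.

Second, a direct substitution, which expresses the conformal inversion of Minkowski space, shows that
\begin{equation}\label{inv}
g\text{ solves \eqref{mode} on $(0,1)$ for }\lambda\quad\Longleftrightarrow\quad(1-\rho^2)^{\lambda-m}g\text{ solves it for }2m-\lambda .
\end{equation}

Third, in the region $|t|<|x|$ we can write the homogeneous solutions as $|x|^{-2-\lambda}G(t/|x|)$, where
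\begin{equation}\label{ext}
(1-y^2)G''+(d-7-2\lambda)yG'+\big((\lambda+2)(d-4-\lambda)-V(y,e_1)\big)G=0
\end{equation}
and $e_1$ is a unit vector. This equation is regular on $(-1,1)$, invariant under $y\mapsto-y$, and has indices $\{0,m-\lambda\}$ at $y=\pm1$. Thus each $\lambda\in\Sigma$ gives a smooth solution $v_\lambda$ of $\Box v=Vv$ on all of $\Omega$, equal to $|t|^{-2-\lambda}g_\lambda(|x|/|t|)$ for $t<0$.

\subsection{Existence of a slowly decaying mode}
We use a recurrence for Taylor coefficients, as is customary for this problem \cite{BC,CDGH,G1}. Put $z=\rho^2$ and $g_\lambda=(b+z)^{-2}h(z)$. Since $g_1$ solves \eqref{mode} for $\lambda=1$, the equation becomes
\begin{multline}\label{heun}
4z(1-z)(b+z)h''+\big((2d-(4\lambda+14)z)(b+z)-16z(1-z)\big)h'\\-(\lambda-1)\big((\lambda+6)b+(\lambda-2)z\big)h=0 .
\end{multline}
The coefficients of $h=\sum_kh_kz^k$ are polynomials in $\lambda$, determined by $h_{-1}=0$, $h_0=1$ and
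\begin{equation}\label{rec}
C_kh_{k+1}=A_kh_k+B_kh_{k-1},
\end{equation}
where
\begin{gather*}
A_k=b(2k+\lambda-1)(2k+\lambda+6)-k(4k+2d-20),\\
B_k=(2k+\lambda-3)(2k+\lambda-4),\qquad C_k=b(k+1)(4k+2d).
\end{gather*}
From $3(d-6)\geq d-4$ we get $b\geq d-\frac{16}3>1$. The limiting characteristic roots of \eqref{rec} are $1$ and $-1/b$. By Poincar\'e's theorem \cite[Chapter 8]{El}, a sequence that satisfies \eqref{rec} for large $k$ either vanishes eventually, or its consecutive ratios converge to one of these roots. The only singular point of \eqref{heun} in $0<|z|<b$ is $z=1$. Therefore $\lambda\in\Sigma$ if and only if $h_{k+1}/h_k$ does not tend to $1$.

\begin{lemma}\label{slow}
\begin{enumerate}
\item We have $-\frac12\notin\Sigma$ and $\Sigma\cap(-1,-\frac12)\neq\emptyset$.
\item The function $\pd_\lambda g_\lambda|_{\lambda=1}$ does not belong to $C^\infty([0,1])$.
\end{enumerate}
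\end{lemma}

\begin{proof}
Let $\lambda\in[-1,1]$. Then $B_k>0$ for $k\geq3$, and for $k\geq2$
\[
A_k\geq b(2k-2)(2k+5)-k(4k+2d-20)\geq k(9b-2d+12)>0 .
\]
So if two consecutive terms with indices $\geq2$ of a solution of \eqref{rec} have the same strict sign, all later terms have that sign, and the ratios tend to $1$.

(1) Let $J_\pm$ be the set of $\lambda\in[-1,-\frac12]$ for which $\pm h_k>0$ and $\pm h_{k+1}>0$ for some $k\geq2$. These sets are relatively open and disjoint, and they do not meet $\Sigma$.

For $\lambda=-1$ we find $h_1=-5/d$, $C_1h_2=16-80/d>0$ and $B_2=0$. Hence $h_3>0$ and $-1\in J_+$.

For $\lambda=-\frac12$ we find
\[
h_1=-\frac{33}{8d},\qquad h_2=-\frac{K}{32bd(d+2)},\qquad K=\tfrac{495}4b-96d+528\geq\tfrac{111}4d-132\geq2(d+2).
\]
Moreover, $B_2=-\frac14$ and $A_2=\frac{95}4b-4(d-6)\geq\frac{79}4b$. Hence $32d\,C_2h_3\leq-\frac{79}2+33<0$, and $-\frac12\in J_-$.

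By connectedness, some $\lambda\in(-1,-\frac12)$ lies in neither set. For this value $h_kh_{k+1}\leq0$ for all $k\geq2$, so $\lambda\in\Sigma$.

(2) At $\lambda=1$ we have $h_k=0$ for $k\geq1$. Hence $\dot h_k=\pd_\lambda h_k|_{\lambda=1}$ satisfies \eqref{rec} for $k\geq2$, and
\[
\dot h_1=\frac7{2d},\qquad C_1\dot h_2=\frac{7(18b-2d+16)}{2d}-1>0,\qquad C_2\dot h_3=A_2\dot h_2+2\dot h_1>0 .
\]
So $\sum_k\dot h_kz^k$ has radius of convergence $1$. This function solves an inhomogeneous version of \eqref{heun} with a polynomial right-hand side. If it were smooth up to $z=1$, it would be holomorphic in $|z|<b$, a contradiction.
\end{proof}

\subsection{Modes at the horizon}

\begin{lemma}\label{hor}
Let $\lambda\in\Sigma$ with $-1<\Re\lambda<0$. Then there is no point $(t_0,x_0)$ with $t_0=|x_0|>0$ near which $v_\lambda$ agrees in $\Omega$ with a function in $L^2(\RR,H^{s-\Re\lambda}(\RR^d))$.
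\end{lemma}

\begin{proof}
Since $2m\in\ZZ$ and $\lambda\neq-\frac12$ by Lemma \ref{slow}, we have $m-\lambda\notin\ZZ$. The profile $G$ of $v_\lambda$ is analytic on $[-1,1)$, and near $y=1$
\[
G(y)=\varphi_1(y)+(1-y)^{m-\lambda}\varphi_2(y)
\]
with analytic $\varphi_1,\varphi_2$, where either $\varphi_2(1)\neq0$ or $\varphi_2\equiv0$.

Suppose that $\varphi_2\equiv0$. Then $G(y)$ and $G(-y)$ both solve \eqref{ext} and are analytic at $y=-1$. They are therefore proportional, so $G$ is even or odd. Thus, as a function of $z$ near infinity, $g_\lambda(\rho)=\rho^{-2-\lambda}G(-1/\rho)$ is $z^{-(\lambda+2)/2}$ or $z^{-(\lambda+3)/2}$ times a holomorphic function of $1/z$. The finite singular points of \eqref{heun} are $0$, $1$ and $-b$, and $h$ is holomorphic near $[0,1]$. So continuation around $z=-b$ has the same effect on $h$ as continuation along a large circle: it multiplies $h$ by $\pm\ee^{-\mathrm i\pi\lambda}$. But the indices of \eqref{heun} at $-b$ are $0$ and $5$, so the only eigenvalue of this monodromy is $1$. This forces $\lambda\in\ZZ$, a contradiction.

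Hence $\varphi_2(1)\neq0$. If $\Re\alpha>0$ and $\alpha\notin\ZZ$, then $r^\alpha\notin H^{\Re\alpha+1/2}(0,\epsilon)$, because all dyadic subintervals contribute the same positive amount to the top order seminorm. We apply this with $r=|x|-t$ and $\alpha=m-\lambda$, for which $\Re\alpha+\frac12=s-\Re\lambda$. The remaining terms of $v_\lambda$ are more regular, and the claim follows.
\end{proof}

\section{Control of the linearized wave evolution}
Let $\sigma\in[\frac12,s+1]$. By \eqref{Vbound} and Gr\"onwall's inequality, the equation $\Box v=Vv$ has a propagator $\U(t,t')$ on $\HH^\sigma$ whenever $tt'>0$. These propagators agree on intersections of the spaces, and the Cauchy problem is also uniquely solvable in their sums. Scale invariance gives $\D_\mu\U(\mu t,\mu t')=\U(t,t')\D_\mu$. Hence
\[
\Sg_-(\tau)=\D_{\ee^{-\tau}}\U(-\ee^{-\tau},-1),\qquad\Sg_+(\tau)=\D_{\ee^\tau}\U(\ee^\tau,1)
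\]
are strongly continuous groups. We call their generators $\Lg_\pm$. By \eqref{scal}, the corresponding free groups $\Sg^0_\pm(\tau)$ have norm $\ee^{\pm(\sigma-s)\tau}$. Duhamel's formula shows that $\Lg_\pm$ is the free generator plus
\[
\Lg_V\f=(0,Wf_1),
\]
which is compact by Lemma \ref{mult}(2). So $\Sg_\pm(\tau)-\Sg_\pm^0(\tau)$ is compact, and the theory of quasi-compact semigroups \cite[Theorems C.7 and V.3.1]{EN} gives the following.

\begin{lemma}\label{qc}
Let $\varkappa>\pm(\sigma-s)$. The spectrum of $\Lg_\pm$ on $\HH^\sigma$ in $\{\Re\lambda\geq\varkappa\}$ consists of finitely many eigenvalues, and their Riesz projection $\Pj$ has finite rank. There is a $\nu>0$ with $\|\Sg_\pm(\tau)(\mathbf I-\Pj)\|\lesssim\ee^{(\varkappa-\nu)\tau}$ for $\tau\geq0$.
\end{lemma}

\subsection{Spectral analysis before and after the blowup time}

\begin{proposition}\label{specpast}
Let $\sigma\in[s,s+1]$ and $\Re\lambda>s-\sigma$. Then $\lambda$ is an eigenvalue of $\Lg_-$ on $\HH^\sigma$ if and only if $\lambda\in\Sigma$, and in this case the eigenspace is spanned by $v_\lambda[-1]$. The generalized eigenspace consists of smooth functions and is the same for all such $\sigma$. For $\lambda=1$ it is spanned by $\e\coloneqq(\pd_tu^*)[-1]$.
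\end{proposition}

\begin{proof}
If $(\lambda-\Lg_-)\f=\f'$, then
\begin{equation}\label{res}
\f=\int_0^\infty\ee^{-\lambda\tau}\Sg_-^0(\tau)(\Lg_V\f+\f')\dd\tau .
\end{equation}
We argue by induction along a Jordan chain, starting with $\f'=0$. Since $\Lg_V\f\in\HH^\beta$ for all $\beta\in[s,s+1]$, formula \eqref{res} shows that $\f\in\HH^\beta$ whenever $\Re\lambda>s-\beta$.

Next, suppose that all derivatives of $\f$ of order at most $k$ have finite $\dot H^\sigma\times\dot H^{\sigma-1}$-norm. By the Leibniz rule and Lemma \ref{mult}(1), the same holds for $\Lg_V\f$ up to order $k+1$. As $\pd^\kappa\Sg^0_-(\tau)=\ee^{-|\kappa|\tau}\Sg^0_-(\tau)\pd^\kappa$, formula \eqref{res} transfers this to $\f$. Hence generalized eigenvectors are smooth.

An eigenvector generates a solution $|t|^{-2-\lambda}g(|x|/|t|)$ with $g$ smooth. Then $g$ is analytic at $\rho=1$, so it is a multiple of $g_\lambda$, and $\lambda\in\Sigma$. Conversely, let $\lambda\in\Sigma$. By \eqref{ext}, the components of $v_\lambda[-1]$ are symbols of order $-2-\Re\lambda$ and $-3-\Re\lambda$. So $v_\lambda[-1]\in\HH^\sigma$ by \eqref{loc}, and it is an eigenvector.

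Finally, a Jordan chain at $\lambda=1$ would give a solution $|t|^{-3}(\widetilde g-g_1\log|t|)$ with $\widetilde g$ smooth. Inside the backward cone, the same expression with $\pd_\lambda g_\lambda|_{\lambda=1}$ in place of $\widetilde g$ is also a solution. Thus $\widetilde g-\pd_\lambda g_\lambda|_{\lambda=1}$ is a multiple of $g_1$, which contradicts Lemma \ref{slow}(2).
\end{proof}

Taking $\sigma=s+1$, we see that $\Sigma\cap\{\Re\lambda\geq\varkappa\}$ is finite for every $\varkappa>-1$. By Theorem \ref{ms} and Lemma \ref{slow}(1), the spectral gap is therefore well defined and satisfies
\begin{equation}\label{gap}
\omega_*\coloneqq-\max\{\Re\lambda\mid\lambda\in\Sigma\setminus\{1\}\}\in(0,1).
\end{equation}

\begin{proposition}\label{specfut}
Let $\sigma\in[\frac12,s+1]$ and $\epsilon>0$. Then $\|\U(t,t')\|_{\HH^\sigma\to\HH^\sigma}\lesssim(t/t')^\epsilon$ for $0<t'\leq t$.
\end{proposition}

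\begin{proof}
We have $\U(t,t')=\D_{1/t}\Sg_+(\log(t/t'))\D_{t'}$. By \eqref{scal} and Lemma \ref{qc}, it suffices to show that $\Lg_+$ has no eigenvalue $-\lambda$ with $\Re\lambda<s-\sigma$. Such an eigenvalue gives a nonzero solution $v=t^{-2-\lambda}g(|x|/t)$ for $t>0$, and $\Re\lambda<m$.

By \eqref{scal}, $\|v[t]\|_{\HH^\sigma}=t^{s-\sigma-\Re\lambda}\|v[1]\|_{\HH^\sigma}\to0$ as $t\downarrow0$. In the region $|x|>t$ this means $G(0)=G'(0)=0$ in \eqref{ext}. Hence $g=0$ for $\rho>1$.

On $[0,1)$, elliptic regularity shows that $g$ is a multiple of $g_\lambda$. Since $\Re(m-\lambda)>0$, it has a limit as $\rho\uparrow1$. A function in $H^{1/2}_{\mathrm{loc}}$ cannot jump, so this limit is zero. Thus $g$ is the Frobenius solution of index $m-\lambda$ at $\rho=1$, and $(1-\rho^2)^{\lambda-m}g\in C^\infty([0,1])$. By \eqref{inv}, $2m-\lambda\in\Sigma$. But $\Re(2m-\lambda)>m\geq1$, in contradiction to Theorem \ref{ms}.
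\end{proof}

\subsection{Strichartz estimates up to and from the blowup time}
For $\sigma\in[s,s+1)$ let $\mathfrak M^\sigma$ be the sum of the generalized eigenspaces of $\Lg_-$ with $\Re\lambda>s-\sigma$. It is a finite-dimensional subspace of $\HH^\sigma$.

\begin{proposition}\label{past}
Let $\sigma\in[s,s+1)$ be such that $\Sigma$ does not meet the line $\Re\lambda=s-\sigma$. For $\f\in\HH^\sigma$ and $F\in Y^\sigma([-1,0))$ there is a unique pair $(\p,v)\in\mathfrak M^\sigma\times X^\sigma([-1,0))$ with
\[
\Box v=Vv+F,\qquad v[-1]=\f-\p .
\]
The map $(\f,F)\mapsto(\p,v)$ is linear and bounded.
\end{proposition}

\begin{proof}
Take $\eta$ as in Lemma \ref{pot}, put $\beta=\sigma+\eta$, and write $t=-\ee^{-\tau}$. Let $\Box v_0=F$ and $v_0[-1]=\f$, and set $\mathbf g(\tau)=\D_{|t|}(0,|t|Vv_0(t))$. By \eqref{scal}, Lemma \ref{pot} and \eqref{Str},
\[
\big\|\ee^{(\sigma-s)\tau}\mathbf g\big\|_{L^2((0,\infty),\HH^\beta)}=\|(0,tVv_0)\|_{Z^{\sigma,\beta}}\lesssim\|\f\|_{\HH^\sigma}+\|F\|_{Y^\sigma}\eqqcolon E .
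\]
We apply Lemma \ref{qc} on $\HH^\beta$ with $\varkappa=s-\sigma>s-\beta$. By Proposition \ref{specpast}, the projection $\Pj$ has range $\mathfrak M^\sigma$, and for some $\nu>0$
\[
\|\Sg_-(\tau)(\mathbf I-\Pj)\|\lesssim\ee^{(s-\sigma-\nu)\tau},\qquad\|\Sg_-(-\tau)\Pj\|\lesssim\ee^{-(s-\sigma+\nu)\tau},\qquad\tau\geq0 .
\]
Define
\[
\mathbf\Phi(\tau)=\int_0^\tau\Sg_-(\tau-\tau')(\mathbf I-\Pj)\mathbf g(\tau')\dd\tau'-\int_\tau^\infty\Sg_-(\tau-\tau')\Pj\mathbf g(\tau')\dd\tau' .
\]
Young's inequality with the kernel $\ee^{-\nu|\tau|}$ bounds $\ee^{(\sigma-s)\tau}\|\mathbf\Phi(\tau)\|_{\HH^\beta}$ by a multiple of $E$ in $L^2\cap L^\infty$. In particular, $\p\coloneqq-\mathbf\Phi(0)\in\mathfrak M^\sigma$ has norm $\lesssim E$. The function $v_1$ given by $v_1[t]=\D_{1/|t|}\mathbf\Phi(\tau)$ satisfies
\[
\Box v_1=V(v_0+v_1),\qquad v_1[-1]=-\p,\qquad\|v_1[\cdot]\|_{Z^{\sigma,\beta}}\lesssim E .
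\]
By Lemma \ref{pot}, $\|V(v_0+v_1)\|_{Y^\sigma}\lesssim E$. So \eqref{Str} gives $\|v_1\|_{X^\sigma}\lesssim E$, and $v=v_0+v_1$ is the desired solution.

For uniqueness, note that $\|\U(t,-1)\p\|_{\HH^\sigma}=\ee^{(\sigma-s)\tau}\|\Sg_-(\tau)\p\|_{\HH^\sigma}$ is unbounded for every nonzero $\p\in\mathfrak M^\sigma$.
\end{proof}

\begin{proposition}\label{fut}
Let $\sigma\in[s,s+1)$. For $\f\in\HH^\sigma$ and $F\in Y^\sigma([0,\infty))$ there is a unique $v\in X^\sigma([0,\infty))$ with $\Box v=Vv+F$ and $v[0]=\f$. It satisfies $\|v\|_{X^\sigma}\lesssim\|\f\|_{\HH^\sigma}+\|F\|_{Y^\sigma}$.
\end{proposition}

\begin{proof}
This time put $\beta=\sigma-\eta$. Let $\Box v_0=F$ and $v_0[0]=\f$, and define $E$ as before. Set
\begin{equation}\label{futformula}
v_1[t]=\int_0^t\U(t,t')\big(0,Vv_0(t')\big)\dd t' .
\end{equation}
Proposition \ref{specfut} with $\epsilon=\eta/2$ gives
\[
t^{-\eta}\|v_1[t]\|_{\HH^\beta}\lesssim\int_0^t\Big(\frac{t'}t\Big)^{\eta/2}\,t'^{-\eta}\|t'Vv_0(t')\|_{\dot H^{\beta-1}}\,\frac{\mathrm dt'}{t'} .
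\]
By Lemma \ref{pot} and Young's inequality, $\|v_1[\cdot]\|_{Z^{\sigma,\beta}}\lesssim E$ and $\|v_1[t]\|_{\HH^\beta}\lesssim t^\eta E$. So $v_1$ has zero data at $t=0$, and $\Box v_1=V(v_0+v_1)$ has $Y^\sigma$-norm $\lesssim E$. Now \eqref{Str} shows that $v=v_0+v_1$ has the stated properties.

If $v\in X^\sigma$ solves the problem with $\f=0$ and $F=0$, then the free energy inequality and Lemma \ref{pot} give $\|v[t']\|_{\HH^\beta}\lesssim t'^\eta$. Hence $\|v[t]\|_{\HH^\beta}\lesssim(t/t')^{\eta/2}t'^\eta\to0$ as $t'\downarrow0$.
\end{proof}

\subsection{The linearized flow through the singularity}

\begin{theorem}\label{lin}
Let $\sigma\in[s,s+\omega_*)$ and $I=[-1,\infty)$. For $\f\in\HH^\sigma$ and $F\in Y^\sigma(I)$ there is a unique pair $(c,v)\in\CC\times X^\sigma(I)$ with
\[
\Box v=Vv+F,\qquad v[-1]=\f-c\,\e .
\]
The map $(\f,F)\mapsto(c,v)$ is linear and bounded, and it preserves reality. If in addition $(\f,F)\in\HH^s\times Y^s(I)$, the pairs obtained for $\sigma$ and for $s$ coincide.
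\end{theorem}

\begin{proof}
Here $\mathfrak M^\sigma$ is spanned by $\e$. The solution from Proposition \ref{past} has $\Box v\in Y^\sigma$ by Lemma \ref{pot}, so $v[t]$ has a limit in $\HH^\sigma$ as $t\uparrow0$. We continue it by Proposition \ref{fut}. Reality follows from uniqueness.

On $[-1,0)$, the solutions for $s$ and $\sigma$ differ by a multiple of $\pd_tu^*$. By Lemma \ref{mult}(3), $|x|^2$ times their difference is bounded for $|x|\leq1$. Since $|x|^2\pd_tu^*$ is unbounded on $|x|=|t|$, this multiple is zero. On $[0,\infty)$, both solutions are then given by the same formula \eqref{futformula}.
\end{proof}

\section{Stability analysis of the nonlinear wave evolution}
In this section the functions $\f$ and $v$ are real, and spaces are taken over $[-1,\infty)$ unless stated otherwise. We fix $\theta=\min\{\frac14,\frac{\omega_*}2\}$. Let $\ell(\f)$ be the number $c$ that Theorem \ref{lin} assigns to $(\f,0)$. Note that $\ell(\e)=1$.

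\subsection{The fixed point problem}

\begin{proposition}\label{fix}
There are $\delta,C>0$ such that for $\|\f\|_{\HH^s}<\delta$ there is a unique pair $(c(\f),v_\f)\in\RR\times X^s$ with $\|v_\f\|_{X^s}\leq C\delta$ that solves \eqref{pert} with $v_\f[-1]=\f-c(\f)\e$.
\begin{enumerate}
\item This pair depends smoothly on $\f$, with $\|v_\f\|_{X^s}\lesssim\|\f\|_{\HH^s}$ and $|c(\f)-\ell(\f)|\lesssim\|\f\|_{\HH^s}^2$.
\item If also $\f\in\HH^{s+1}$, then $\|v_\f\|_{X^\sigma}\lesssim\|\f\|_{\HH^s\cap\HH^{s+1}}$ for every $\sigma\in[s,s+\omega_*)$. The constant depends on $\sigma$ and on an upper bound for the right-hand side.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal K(\f,F)$ be the function $v$ from Theorem \ref{lin}. The problem is equivalent to $v=\mathcal K(\f,N(v))$. By Lemma \ref{nonlin}, the right-hand side is a contraction on the ball of radius $C\delta$ in $X^s$ if $C$ is large and $\delta$ is small. It is polynomial in $(\f,v)$, so the implicit function theorem gives (1).

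For (2), the Picard iterates starting at $0$ satisfy
\[
\|v_{j+1}\|_{X^{s+\theta}}\lesssim\|\f\|_{\HH^{s+\theta}}+\|v_j\|_{X^s}\|v_j\|_{X^{s+\theta}}
\]
by Theorem \ref{lin} and Lemma \ref{nonlin}. After shrinking $\delta$ once, they are bounded by a multiple of $\|\f\|_{\HH^{s+\theta}}$, and so is $\|v_\f\|_{X^{s+\theta}}$ by Fatou's lemma. If $v_\f\in X^\sigma$, $0\leq\theta'\leq\theta$ and $\sigma+\theta'<s+\omega_*$, then Lemma \ref{nonlin} gives $N(v_\f)\in Y^{\sigma+\theta'}$, and Theorem \ref{lin} gives $v_\f\in X^{\sigma+\theta'}$. This step needs no smallness, and finitely many steps prove (2).
\end{proof}

\subsection{Uniqueness across the singularity}

\begin{proposition}\label{uniq}
There is an $\varepsilon_0>0$ with the following property. Let $u^*+v$ and $u^*+\widetilde v$ be weak solutions on $[-1,t_1)$ with the same data at $t=-1$. If $|x|^2|v|\leq\varepsilon_0$ and $|x|^2|\widetilde v|\leq\varepsilon_0$ in a neighbourhood of the axis, then $v=\widetilde v$.
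\end{proposition}

\begin{proof}
The difference $w=\widetilde v-v$, extended by zero to $t<-1$, solves $\Box w=(V+Q)w$, where
\[
Q=-(d-4)\big(3(1+|x|^2u^*)(v+\widetilde v)+|x|^2(v^2+v\widetilde v+\widetilde v^2)\big).
\]
Suppose that $w\neq0$, and let $t_0$ be maximal such that $w=0$ for $t<t_0$. Away from the axis $V+Q$ is locally bounded. By finite speed of propagation, $w$ is supported in $\{|x|\leq t-t_0\}$.

For small $h>0$ we have $|x|^2(|w|+|Q|)\lesssim\varepsilon_0$ on $K_h=\{|x|\leq t-t_0\leq h\}$. Also $|x|^2|V|\lesssim1$. Since $\||x|^{-3}\|_{L^2(K_h)}\simeq h^m$, the functions $|x|^{-1}w$ and $|x|\Box w$ have $L^2(K_h)$-norm $\lesssim h^m$. By \eqref{Kato}, $w[\cdot]$ is continuous in $\HH^{1/2}$ near $t_0$, and
\begin{equation}\label{apriori}
\|w[t_0+h]\|_{\HH^{1/2}}\lesssim h^m\leq h .
\end{equation}

\emph{Case $t_0\neq0$.} Then $|x|^2|V|\lesssim h^2/t_0^2$ on $K_h$. So \eqref{Kato} gives
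\[
\big\||x|^{-1}w\big\|_{L^2(K_h)}\lesssim(\varepsilon_0+h^2/t_0^2)\big\||x|^{-1}w\big\|_{L^2(K_h)} .
\]
For small $\varepsilon_0$ and $h$ we get $w=0$ on $K_h$, which contradicts the choice of $t_0$.

\emph{Case $t_0=0$.} By \eqref{Vbound} with $\alpha=\beta=\frac12$ and Gr\"onwall's inequality, \eqref{Kato} also holds for $\Box-V$ on $[2^j,2^{j+1}]$, uniformly in $j$. Let $\mathbf w_j=w[2^j]$ for $j\leq j_0$, with $2^{j_0}$ small. We apply this estimate with $F_1=Qw$, first to $w$ and then to $w[t]-\U(t,2^j)\mathbf w_j$. For small $\varepsilon_0$ we obtain
\[
\big\||x|^{-1}w\big\|_{L^2([2^j,2^{j+1}]\times\RR^d)}\lesssim\|\mathbf w_j\|_{\HH^{1/2}},\qquad\|\mathbf r_j\|_{\HH^{1/2}}\lesssim\varepsilon_0\|\mathbf w_j\|_{\HH^{1/2}},
\]
where $\mathbf r_j=\mathbf w_{j+1}-\U(2^{j+1},2^j)\mathbf w_j$.

By \eqref{apriori}, $A=\sup_{j\leq j_0}2^{-j}\|\mathbf w_j\|_{\HH^{1/2}}$ is finite. Proposition \ref{specfut} gives $\|\U(2^i,2^j)\|\lesssim2^{(i-j)/2}$ on $\HH^{1/2}$. So $\U(2^i,2^j)\mathbf w_j\to0$ as $j\to-\infty$, and
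\[
\mathbf w_i=\sum_{j<i}\U(2^i,2^{j+1})\mathbf r_j,\qquad2^{-i}\|\mathbf w_i\|_{\HH^{1/2}}\lesssim\varepsilon_0A\sum_{j<i}2^{(j-i)/2}\lesssim\varepsilon_0A .
\]
For small $\varepsilon_0$ this forces $A=0$. Hence $w=0$ for $t<2^{j_0}$, again a contradiction.
\end{proof}

\subsection{Proof of the main results}\label{SecProof}

\begin{proof}[Proof of Theorem \ref{Main1}]
For $T$ near $1$ put
\[
\f_T=\D_T\f+u^*[-1/T]-u^*[-1].
\]
The map $(\f,T)\mapsto\f_T$ is continuous into $\HH^s$. The $t$-derivatives of $u^*$ at $t$ near $-1$ are symbols of order $-4$ in $x$. So for all $\beta\in[s,s+1]$,
\begin{equation}\label{taylor}
u^*[-1/T]-u^*[-1]=(T-1)\e+O(|T-1|^2)\quad\text{in }\HH^\beta .
\end{equation}
Proposition \ref{fix} now gives $c(\f_T)=T-1+O(\|\f\|_{\HH^s}+|T-1|^2)$. If $\delta_0$ is small, the intermediate value theorem yields a $T$ with $|T-1|\lesssim\|\f\|_{\HH^s}$ and $c(\f_T)=0$. Set
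\begin{equation}\label{resc}
u(t,x)=T^{-2}(u^*+v_{\f_T})\Big(\frac{t-T}T,\frac xT\Big).
\end{equation}
The distribution $\Box u^*-\mathcal F(u^*)$ is supported at the origin and homogeneous of degree $-4>-(d+1)$, so it vanishes. Hence $u$ is a weak solution. Since $\D_Tu^*[-1]=u^*[-1/T]$, its data are $u_1^*[0]+\f$. The estimate in (1) follows from \eqref{emb} and Lemma \ref{mult}(3). By Lemmas \ref{pot} and \ref{nonlin} we have $\Box v_{\f_T}\in Y^s$, which proves (2).

We arrange that $M\delta_0\leq\varepsilon_0$. Then the first claim in (3) is Proposition \ref{uniq}. Now let $(T',\widetilde u)$ be a second pair as in (3), and put $t_*=\min\{T,T'\}$. By Lemma \ref{mult}(3), both $|x|^2(u-u_T^*)$ and $|x|^2(\widetilde u-u_{T'}^*)$ tend to zero as $x\to0$, locally uniformly in $t\geq0$. The first claim therefore applies on $[0,t_*)$ and gives $\widetilde u=u$ there. Consequently $|x|^2(u_T^*-u_{T'}^*)\to0$ along $|x|=t_*-t\downarrow0$. If $T\neq T'$, this limit is $\pm a/(b+1)$. So $T=T'$, and the first claim applies on $[0,\infty)$.

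In particular, the zero $T$ of $c(\f_T)$ is unique. Together with compactness and the continuity of $(\f,T)\mapsto c(\f_T)$, this shows that $T$ depends continuously on $\f$. By \eqref{resc}, so does $(u-u_T^*)[t]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
We work with $v=v_{\f_T}$ on $[-1,\infty)$ and return to $u$ by \eqref{resc}. Since $\f_T\in\HH^s\cap\HH^{s+1}$, Proposition \ref{fix}(2) gives $v\in X^\sigma$ for all $\sigma\in[s,s+\omega_*)$. This is the first claim in (2).

\medskip
(1) Near $t=-1$ there is a smooth solution with the given data, which for large $|x|$ is a time translate of $u^*$. By Proposition \ref{uniq} it equals $u^*+v$. Hence $\mu\mapsto\D_\mu v[-\mu]$ is a smooth curve in $\HH^s$ for $\mu\leq1$ close to $1$. The dilates $v^\mu(t,x)=\mu^2v(\mu t,\mu x)$ solve \eqref{pert}, have these data, and are small in $X^s$. For small $\delta_0$ they are therefore the solutions given by Proposition \ref{fix}, and they depend smoothly on $\mu$ in $X^s$. Differentiating at $\mu=1$, we obtain
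\[
(t\pd_t+x\cdot\nabla+2)^kv\in X^s\qquad\text{for all }k\geq0 .
\]

For either sign of $t$, put $\tau=\log|t|$ and $\phi(\tau,\xi)=t^2v(t,|t|\xi)$. Then $\pd_\tau$ corresponds to the above scaling field. By \eqref{emb}, all $\pd_\tau^k\phi$ belong to $L^2_\tau L^{2d/3}_\xi$, and hence to $L^\infty_\tau L^{2d/3}_\xi$. By Lemma \ref{mult}(3), all $|\xi|^2\pd_\tau^k\phi$ are bounded. Equation \eqref{pert} reads
\[
(\pd_\tau-\xi\cdot\nabla-3)(\pd_\tau-\xi\cdot\nabla-2)\phi-\Delta\phi=W\phi-(d-4)\big(3(1+|\xi|^2u^*(1,\xi))+|\xi|^2\phi\big)\phi^2 .
\]
After $k$ differentiations in $\tau$, this is an equation for $\pd_\tau^k\phi$ with principal part $(\xi^i\xi^j-\delta^{ij})\pd_i\pd_j$, which is elliptic for $|\xi|<1$. The other terms are smooth multiples of $\pd_\tau^j\phi$ and $\nabla\pd_\tau^j\phi$, and bounded multiples of $\pd_\tau^i\phi\,\pd_\tau^j\phi$.

Suppose that all $\pd_\tau^k\phi$ are bounded in $L^p_{\mathrm{loc}}(\{|\xi|<1\})$, uniformly in $\tau$, for some $p\geq\frac{2d}3$. Interior elliptic estimates then give the same for every $\widetilde p\leq\infty$ with $1/\widetilde p>\max\{\frac2p-\frac2d,\frac1p-\frac1d\}$. We can thus pass from $\frac{2d}3$ to $\frac{9d}{10}$, then to $2d$, and then to $\infty$. The usual bootstrap now yields
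\begin{equation}\label{interior}
\sup_\tau\|\pd_\tau^k\phi(\tau,\cdot)\|_{C^j(\{|\xi|\leq\rho_0\})}<\infty\qquad\text{for all }j,k\text{ and all }\rho_0<1 .
\end{equation}

In particular, $v$ is smooth for $|x|<t$. By \eqref{interior} and Lemma \ref{mult}(3), $u^*+v$ is locally bounded in $\Omega\cap\{t\geq-1\}$. This set contains the backward cones of its points, truncated at $t=-1$. A solution of \eqref{YM} with smooth data stays smooth in such a cone as long as it stays bounded. So $v$ is smooth in $\Omega\cap\{t\geq-1\}$ as well.

\medskip
(2) Recall that $|u^*|\simeq(|t|+|x|)^{-2}$. For $|x|\geq|t|/2$, the pointwise bound follows from $v\in X^{s+\omega}$ and Lemma \ref{mult}(3). For $|x|\leq|t|/2$, choose $\omega<\omega'<\omega_*$. By \eqref{scal} we have $\|\phi(\tau,\cdot)\|_{\dot H^{s+\omega'}}\lesssim|t|^{\omega'}$. Interpolating with \eqref{interior} for large $j$ gives $|\phi|\lesssim|t|^\omega$ on $|\xi|\leq\frac12$ if $|t|\leq1$. For $|t|\geq1$ this bound is contained in \eqref{interior}.

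\medskip
(3) Fix $\sigma$ with $s+\omega_*<\sigma<\min\{s+\omega_*+\theta,s+1\}$ such that $\Sigma$ has no point with $s-\sigma\leq\Re\lambda<-\omega_*$. Then
\[
\mathfrak M^\sigma=\langle\e\rangle\oplus\mathfrak M_*,
\]
where $\mathfrak M_*\neq\{0\}$ is the sum of the generalized eigenspaces with $\Re\lambda=-\omega_*$. Let $\Lambda(\f,F)$ be the $\mathfrak M_*$-component of the vector $\p$ in Proposition \ref{past}. By uniqueness, $\Lambda(\e,0)=0$ and $\Lambda(\cdot,0)$ is the identity on $\mathfrak M_*$. Since test functions are dense in $\HH^\sigma$,
\[
\mathcal D_0\coloneqq\{\f\in\mathcal D\mid\Lambda(\f,0)=0\}
\]
is a proper subspace of $\mathcal D$.

Let $\f\in\mathcal D\setminus\mathcal D_0$ and consider the perturbation $\varepsilon\f$. Then $T-1=O(\varepsilon)$, and \eqref{taylor} gives $v[-1]=\varepsilon\f+(T-1)\e+o(\varepsilon)$ in $\HH^\sigma$. Proposition \ref{fix}(2) and Lemma \ref{nonlin} give
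\[
\|N(v)\|_{Y^\sigma}\lesssim\|v\|_{X^{\sigma-\theta}}\|v\|_{X^{s+\theta}}\lesssim\varepsilon^2 .
\]
Therefore
\[
\p_*\coloneqq\Lambda(v[-1],N(v))=\varepsilon\Lambda(\f,0)+o(\varepsilon)\neq0
\]
for small $\varepsilon\neq0$.

For smooth data $\p$ at $t=-1$, let $v^\p$ be the smooth solution of the linear equation $\Box v^\p=Vv^\p$ in $\Omega$. Proposition \ref{past}, applied to $(v[-1],N(v))$, gives a constant $c$ and a function $w\in X^\sigma([-1,0))$ with $\Box w=Vw+N(v)$ such that
\begin{equation}\label{decomp}
v=c\,\pd_tu^*+v^{\p_*}+w
\end{equation}
for $-1\leq t<0$. By Proposition \ref{fut}, $w$ extends to a solution in $X^\sigma([-1,\infty))$. The difference of the two sides of \eqref{decomp} solves the homogeneous linear equation in $\Omega$ and vanishes for $t<0$. By finite speed of propagation, \eqref{decomp} holds in all of $\Omega\cap\{t\geq-1\}$.

Fix a point with $t_0=|x_0|>0$. Call a function \emph{regular} if, near this point, it agrees in $\Omega$ with an element of $L^2(\RR,H^{s+\omega_*}(\RR^d))$. The functions $u^*$, $\pd_tu^*$ and $w$ are regular. So it remains to show that the subspace
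\[
\mathfrak R=\{\p\in\mathfrak M_*\mid v^\p\text{ is regular}\}
\]
is trivial. As $\mathfrak R$ is finite-dimensional, one neighbourhood works for all its elements. The solution with data $\Sg_-(\tau)\p$ is $\ee^{-2\tau}v^\p(\ee^{-\tau}t,\ee^{-\tau}x)$. Hence $\mathfrak R$ is invariant under $\Sg_-(\tau)$ for small $\tau$, and thus under $\Lg_-$. If $\mathfrak R\neq\{0\}$, it contains an eigenvector $v_\lambda[-1]$ with $\Re\lambda=-\omega_*\in(-1,0)$. This contradicts Lemma \ref{hor}.
\end{proof}

\appendix
\section{Multipliers on homogeneous Sobolev spaces}
The facts in this appendix are standard, and we include the short proofs. Let $\varphi$ be a smooth radial function supported in $\{\frac12<|x|<2\}$ with $\sum_j\varphi(2^{-j}x)=1$ for $x\neq0$. For $|\alpha|\leq s+1$,
\begin{equation}\label{loc}
\|f\|_{\dot H^\alpha(\RR^d)}^2\simeq\sum_{j\in\ZZ}2^{j(d-2\alpha)}\|\varphi f(2^j\cdot)\|_{H^\alpha(\RR^d)}^2 .
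\end{equation}
Indeed, consider the map $f\mapsto(\varphi f(2^j\cdot))_j$ and its left inverse $(f_j)_j\mapsto\sum_j(\widetilde\varphi f_j)(2^{-j}\cdot)$, where $\widetilde\varphi\in C_c^\infty(\RR^d\setminus\{0\})$ equals $1$ on the support of $\varphi$. For integers $0\leq\alpha<\frac d2$ both maps are bounded, by Hardy's inequality. Duality and complex interpolation give the remaining cases, since $\lceil s+1\rceil<\frac d2$.

\begin{lemma}\label{mult}
Let $|\alpha|,|\beta|\leq s+1$.
\begin{enumerate}
\item If $|\pd^\kappa\zeta(x)|\lesssim|x|^{-|\kappa|}$ for all $\kappa$, then multiplication by $\zeta$ is bounded on $\dot H^\alpha$.
\item Multiplication by $W(|x|)$ is bounded from $\dot H^\alpha$ to $\dot H^\beta$ if $0\leq\alpha-\beta\leq2$, and compact if $0<\alpha-\beta<2$.
\item If $\alpha>\frac12$ and $f$ is radial, then $|x|^{d/2-\alpha}|f(x)|\lesssim\|f\|_{\dot H^\alpha}$. The left-hand side tends to zero as $x\to0$, uniformly for $f$ in compact subsets of $\dot H^\alpha_{\mathrm{rad}}$.
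\item If $0\leq\alpha\leq s$ and $f,g$ are radial, then $\||x|^2fg\|_{\dot H^\alpha}\lesssim\|f\|_{\dot H^s}\|g\|_{\dot H^\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We estimate each term in \eqref{loc} separately. For (1), the functions $\zeta(2^j\cdot)$ are bounded with all derivatives on the annulus, uniformly in $j$.

For (2), multiplication by $W$ acts on the $j$-th weighted term with norm $\lesssim2^{j(\alpha-\beta)}(1+2^j)^{-2}$. If $0<\alpha-\beta<2$, these norms tend to zero as $|j|\to\infty$, and each of the operators is compact by Rellich's theorem.

For a radial function supported in a fixed annulus and $\alpha\geq0$, the $H^\alpha(\RR^d)$-norm is equivalent to the $H^\alpha(\RR)$-norm of its profile. So (3) follows from $H^\alpha(\RR)\subset L^\infty(\RR)$, and from the fact that the tails of the sum \eqref{loc} are uniformly small on compact sets. Finally, (4) follows from the product estimate $H^s(\RR)\cdot H^\alpha(\RR)\subset H^\alpha(\RR)$, which holds since $s>\frac12$, together with $d-2s=4$.
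\end{proof}

\end{document}
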